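\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\eps}{\varepsilon}
\newcommand{\sur}{\operatorname{sur}}
\newcommand{\asur}{\overline{\operatorname{sur}}}
\newcommand{\rev}{\operatorname{rev}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}

\title{Fewer Passes for Semi-Streaming Weighted Matching\\ in General Graphs via Online Prices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic semi-streaming algorithm that finds a $(1-\eps)$-approximate maximum weight matching of a general $n$-vertex graph in
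$O(\min\{1/\eps^2,\ \sqrt{\log n}/\eps\})$ passes.
It runs in polynomial time, and on unweighted graphs it uses $O(n/\eps^2)$ words.
The best earlier pass bounds were $O(1/\eps^2)$ for unweighted graphs (Terao~['26], Chen~['26]), $O(\log(1/\eps)/\eps^2)$ for weighted graphs (Chen~['26]), and $O(\log n/(\eps\log\log n))$ (Ahn and Guha~[TOPC'18], Assadi~[TheoretiCS'25]).
The bound $O(\sqrt{\log n}/\eps)$ is new even for unweighted bipartite graphs.

A randomized variant makes $O(\sqrt p/\eps)$ passes in $n^{1+1/p}\poly(\log n,1/\eps)$ space, where $O(p/\eps)$ passes were known.
Both algorithms let each vertex sell its capacity at a price that it revises during a pass.
We do not settle whether $O(1/\eps)$ passes suffice in semi-streaming space, but we show that no better pricing rule can improve our deterministic bound within our analysis.
\end{abstract}

\section{Introduction}

A semi-streaming algorithm~\cite{FKMSZ} reads the edges of an $n$-vertex graph $G=(V,E)$ from a stream in adversarial order.
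It may read the stream several times, but its memory is nearly linear in $n$.
We ask how many passes it needs to find a $(1-\eps)$-approximate maximum matching with $n\cdot\poly(\log n,1/\eps)$ space.

One line of work seeks pass bounds that depend on $\eps$ alone.
It began with the $(1/\eps)^{O(1/\eps)}$ passes of McGregor~\cite{McG}.
For bipartite graphs, Assadi, Liu, and Tarjan~\cite{ALT} reached $O(1/\eps^2)$, refining a bound of Ahn and Guha~\cite{AG13}, and this extends to weights~\cite{BCDLST}.
For general graphs, the exponent of $1/\eps$ fell from $19$~\cite{FMU} to $6$~\cite{MMSS} and $4$~\cite{IKY}.
Recently, Terao~\cite{Ter} and Chen~\cite{Chen} each obtained $O(1/\eps^2)$ passes.
For weighted general graphs, Chen proved the bound $O(\log(1/\eps)/\eps^2)$, which Terao also announced.

A second line accepts a dependence on $n$ in return for a linear dependence on $1/\eps$.
Ahn and Guha~\cite{AG18} and Assadi~\cite{Ass} achieve $O(p/\eps)$ passes with $n^{1+1/p}\poly(\log n,1/\eps)$ space.
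With a polylogarithmic overhead in space, this is $O(\log n/(\eps\log\log n))$ passes.

Assadi~\cite{Ass} asked whether $O(1/\eps)$ passes suffice for bipartite graphs (Open Question~1), and whether $O(1/\eps^2)$ passes suffice for general graphs, weighted or not (Open Question~2).
We improve on both lines of work.
Below, the weights are integers in $[1,W]$ and $\Delta<n$ is the maximum degree.

\begin{theorem}\label{thm:main}
For every $\eps\in(0,1)$, a deterministic polynomial-time algorithm finds a $(1-\eps)$-approximate maximum weight matching of a general graph in
\[
O\Bigl(\min\Bigl\{\frac1{\eps^2},\ \frac{\sqrt{\log 2\Delta}}{\eps}\Bigr\}\Bigr)
\]
passes, using $O(n\eps^{-2}\log 2W)$ words of space.\footnote{A word has $O(\log(nW/\eps))$ bits. As usual, every pass reads the same stream. Only the second term of Theorem~\ref{thm:main} uses this. The first term and Theorem~\ref{thm:random} hold even if the order changes between passes.}
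\end{theorem}

\begin{theorem}\label{thm:random}
For every $\eps\in(0,1)$ and $p\ge1$, a randomized algorithm finds a $(1-\eps)$-approximate maximum weight matching of a general graph with probability at least $1-1/n$.
It makes $O(\sqrt p/\eps)$ passes and uses $O(n^{1+1/p}\eps^{-4}\log 2W)$ words of space.
\end{theorem}

For $W=1$, Theorem~\ref{thm:main} has the same space bound as the main theorem of~\cite{Ter}, and it makes asymptotically fewer passes whenever $\eps=o(1/\sqrt{\log n})$.
For weighted graphs it removes the factor $\log(1/\eps)$, which completes the answer to Open Question~2.
Theorem~\ref{thm:random} gives $O(\eps^{-1}\sqrt{\log n/\log\log n})$ passes in semi-streaming space.
We fall short of Open Question~1: for unweighted graphs with $\eps$ fixed and $n\to\infty$, our bound is still $O(1/\eps^2)$.

We call our method the \emph{online price approach}.
Each vertex releases one unit of capacity per pass, and it quotes a price that grows by $1/a$ for each unit sold beyond what it has released.
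An edge is stored when its weight exceeds the prices of its endpoints.
Over $T$ passes, this incurs two errors per vertex.
The first is $O(a)$ in total, because prices move slowly.
The second is $O(1/a)$ in each pass, because an edge may be refused just before a release lowers the price.
Balancing them gives the relative error $O(1/\sqrt T)$.
\textbf{Our main point is that the second error can be cut from $O(T/a)$ to $O((\log n)/a)$.}
With $a\approx\sqrt{\log n}$, the relative error becomes $O(\sqrt{\log n}/T)$.
For Theorem~\ref{thm:main}, each vertex learns where in the stream to release its capacity.
For Theorem~\ref{thm:random}, we sample the edges that a release has left uncovered in earlier passes.

\subsection{Additional Related Work}

We borrow several ideas.
From Terao~\cite{Ter} we take the treatment of general graphs: price only the vertices, optimize exactly over the stored edges, and use that small odd sets span few edges.
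Raising prices with the load is the water-filling method of online matching, which Kapralov~\cite{Kap} ran for several passes on vertex-arrival streams.
Slicing weights into layers follows the decomposition of Kao, Lam, Sung, and Ting~\cite{KLST} and the analysis of online weighted matching in~\cite{DHKMY}.
Our learning rule uses exponential weights~\cite{LW}.
Balancing a quadratic against an entropic regularizer is familiar from Nesterov's smoothing~\cite{Nes}, and accelerated methods were applied to streaming matching in~\cite{AJJST}.
The reweighted sampling is due to Clarkson~\cite{Cla} and was applied to matching by Assadi~\cite{Ass}.
We analyze it by the double counting of G\"artner and Welzl~\cite{GW}.

The best lower bound for constant $\eps$ is $\Omega(\log(1/\eps))$ passes.
It was proved conditionally by Assadi and Sundaresan~\cite{AS}, and unconditionally by Liu, Naidu, Nguyen, and Sundaresan~\cite{LNNS}.
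In one pass, the ratio $1/2$ cannot be beaten~\cite{AJX}.

\section{Preliminaries}

\paragraph{Notation.}
The graph $G$ is simple, and we assume that it has no isolated vertices.
We write $[k]=\{1,\dots,k\}$.
For $H\subseteq E$, let $\mu_w(H)$ be the maximum weight of a matching in $H$.
For $y\in\mathbb R^V$, let $y(V)=\sum_v y_v$.
For numbers $z_S$ indexed by the odd sets $S\subseteq V$, let
\[
z(e)=\sum_{S\supseteq e}z_S\qquad\text{and}\qquad |z|=\sum_S z_S\,\frac{|S|-1}{2}.
\]

\paragraph{Duality.}
We use the dual of the weighted matching problem.

\begin{theorem}[Edmonds~\cite{Edm}]\label{thm:edmonds}
For every $H\subseteq E$, there are $y\ge0$ and $z\ge0$ with $y(V)+|z|=\mu_w(H)$ such that $y_u+y_v+z(e)\ge w_e$ for every edge $e=\{u,v\}\in H$.
\end{theorem}

\begin{lemma}\label{lem:dual}
Let $N$ be a positive integer.
In Theorem~\ref{thm:edmonds}, we may require $z_S=0$ for all $|S|>N$ if we only ask that $y(V)+|z|\le(1+1/N)\mu_w(H)$.
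\end{lemma}

\begin{proof}
For each $S$ with $|S|>N$, add $z_S/2$ to $y_v$ for all $v\in S$, and then set $z_S$ to zero.
All edges stay covered, and the cost of $S$ grows by the factor $|S|/(|S|-1)\le1+1/N$.
\end{proof}

\section{Online Price Approach}

We first describe an algorithm that works with any pricing rule, and we give a condition under which its output is good.
We then meet the condition in different ways.

\subparagraph*{Parameters.}
Let $N$ be the least power of two with $N\ge32/\eps$.
Let $a\in[1,N]$ be a power of two, to be chosen later, and set
\[
T=aN,\qquad R=N/a,\qquad \kappa=1/R=a/N .
\]

\subparagraph*{Accounts.}
Let $L=\lceil\log_2W\rceil$.
Cut $[0,2^L]$ into the layers $I_0=[0,1]$ and $I_i=[2^{i-1},2^i]$ for $i\in[L]$.
An \emph{account} is a pair $\alpha=(v,i)$ of a vertex and a layer, and $\lambda_\alpha$ denotes the length of $I_i$.
An edge $e$ has \emph{height} $k_e=\lceil\log_2w_e\rceil$ and uses the accounts
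\[
A(e)=\{(v,i): v\in e,\ i\le k_e\},\qquad\text{so that}\qquad \sum_{\alpha\in A(e)}\lambda_\alpha=2\cdot2^{k_e}\le4w_e .
\]
In an unweighted graph, the accounts are simply the vertices.

\subparagraph*{Prices.}
Each account goes through a sequence of \emph{steps}.
At step $t$, it quotes a price $q_t\in\{0,1/N,\dots,1\}$ and then receives a \emph{load} $x_t\in\{0,\kappa\}$.
A \emph{pricing rule} determines $q_t$ from the account's own earlier steps.
Our rules have the following property.
\begin{enumerate}
\item[(R)] An account whose total load so far is at least $T+a$ quotes $1$.
\end{enumerate}
If each account $\alpha\in A(e)$ currently quotes $q_\alpha$, the \emph{surplus} of $e$ is
\[
\sur(e)=\Bigl(1-\frac{12}N\Bigr)w_e-\sum_{\alpha\in A(e)}\lambda_\alpha q_\alpha .
\]
To \emph{buy} $e$ is to give the load $\kappa$ to every account in $A(e)$.
All other loads are zero.

\subsection{Trading Procedure}

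Algorithm~\ref{alg:trade} runs for $T$ \emph{rounds} and keeps a set $H$ of stored edges.
A round consists of one pass followed by $R$ \emph{matching steps}, which do not read the stream.
The set $F_s$ is empty except in Section~\ref{sec:sample}.
Ties between matchings are broken by a fixed rule.

\begin{algorithm}[ht]
\caption{\textsc{Trade}}\label{alg:trade}
\begin{algorithmic}[1]
\Procedure{Offer}{$e$}
  \State Every account of an endpoint of $e$ takes an \emph{offer step}.
  \State If $e\notin H$ and $\sur(e)>0$, insert $e$ into $H$ and buy it.
\EndProcedure
\Statex
\State $H\gets\emptyset$.
\For{$s=1,\dots,T$}
  \State In one pass, call \Call{Offer}{$e$} for every edge $e$ of the stream.
  \For{$r=1,\dots,R$}
    \State Call \Call{Offer}{$e$} for every $e\in F_s$, in lexicographic order.
    \State Every account takes a \emph{matching step}.
    \State Buy the edges of a matching of maximum surplus in $\{e\in H:\sur(e)>0\}$.
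  \EndFor
\EndFor
\State \Return a maximum weight matching of $H$.
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:purchases}
Under (R), \textsc{Trade} makes at most $B:=n(L+1)N^2$ purchases. In particular, $|H|\le B$.
\end{lemma}

\begin{proof}
Fix a vertex $v$ and a height $k$.
After $(T+a)/\kappa=N^2+N$ purchases of edges of height $k$ at $v$, the accounts $(v,0),\dots,(v,k)$ all quote $1$.
From then on, each such edge $e$ costs at least $2^k\ge w_e$ and is not bought.
Every purchase is counted at two vertices, so the total is at most $n(L+1)(N^2+N)/2\le B$.
\end{proof}

For an account $\alpha$, define its final load and its \emph{revenue} by
\[
\ell_\alpha=\sum_tx_t,\qquad \rev_\alpha=\sum_tx_t\Bigl(q_t+\frac3N\Bigr).
\]
For an edge $e$, let $\asur_s(e)$ be its average surplus over the $R$ matching steps of round $s$.
Let $s_e$ be the first $s$ such that $e\in H$ at the end of the pass of round $s$, with $s_e=T+1$ if there is none.
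Then $e$ is refused, with $\sur(e)\le0$, in the pass of every round $s<s_e$.

Fix a maximum weight matching $M$ of $G$.
The next proposition is the only place where the graph structure enters.

\begin{proposition}\label{prop:cert}
Suppose that there are numbers $P_\alpha\ge0$ such that
\begin{align}
P_\alpha+y(\ell_\alpha-T)&\le\rev_\alpha+3a
&&\text{for all accounts $\alpha$ and all $y\in[0,1]$},\label{eq:A}\\
\sum_{\alpha\in A(e)}\lambda_\alpha P_\alpha&\ge(T-16a)w_e-\sum_{s=s_e}^{T}\asur_s(e)
&&\text{for all $e\in M$}.\label{eq:B}
\end{align}
Then the final set $H$ satisfies $\mu_w(H)\ge(1-32/N)\,w(M)\ge(1-\eps)\,w(M)$.
\end{proposition}

\begin{proof}
Let $\Lambda$ be $\kappa$ times the total weight of all purchases.
Let $\Sigma$ be $\kappa$ times their total surplus, each taken at the time of purchase.
A purchase of $e$ adds at most $\kappa(w_e-\sur(e))$ to $\sum_\alpha\lambda_\alpha\rev_\alpha$, since $\frac3N\cdot4w_e=\frac{12}Nw_e$.
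Hence
\begin{equation}\label{eq:rev}
\sum_\alpha\lambda_\alpha\rev_\alpha\le\Lambda-\Sigma .
\end{equation}

Let $A(M)$ be the union of the disjoint sets $A(e)$ for $e\in M$.
At each matching step of round $s$, the edges $e\in M$ with $s_e\le s$ form a matching in $H$.
Their total surplus is thus at most that of the matching that is bought.
Summing \eqref{eq:B} over $M$ and using $\kappa=1/R$, we get
\begin{equation}\label{eq:primal}
\sum_{\alpha\in A(M)}\lambda_\alpha P_\alpha\ge(T-16a)\,w(M)-\Sigma .
\end{equation}

Take $(y,z)$ from Lemma~\ref{lem:dual} for the final set $H$.
For $\alpha=(v,i)$, let $y_\alpha\in[0,1]$ be the fraction of $I_i$ that lies in $[0,y_v]$.
Then $\sum_\alpha\lambda_\alpha y_\alpha\le y(V)$, and every edge $e=\{u,v\}\in H$ has
\[
\sum_{\alpha\in A(e)}\lambda_\alpha y_\alpha=\min\{y_u,2^{k_e}\}+\min\{y_v,2^{k_e}\}\ge w_e-z(e).
\]
Consider an odd set $S$ with $|S|\le N$.
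Each edge is bought in at most one offer, so the offers account for at most $\binom{|S|}2\le N(|S|-1)/2$ purchases inside $S$.
Each of the $TR=N^2$ matching steps accounts for at most $(|S|-1)/2$ more.
Since $\kappa(N+N^2)=T+a$, summing over all purchases gives
\begin{equation}\label{eq:dual}
\sum_\alpha\lambda_\alpha y_\alpha\ell_\alpha\ge\Lambda-(T+a)|z| .
\end{equation}

For $\alpha\in A(M)$, use \eqref{eq:A} with $y=y_\alpha$.
For $\alpha\notin A(M)$, use \eqref{eq:A} with $y=1$, drop $P_\alpha$, and multiply by $y_\alpha$, which gives $y_\alpha(\ell_\alpha-T)\le\rev_\alpha+3ay_\alpha$.
Add these inequalities with the coefficients $\lambda_\alpha$:
\[
\sum_{\alpha\in A(M)}\lambda_\alpha P_\alpha+\sum_\alpha\lambda_\alpha y_\alpha\ell_\alpha
\le\sum_\alpha\lambda_\alpha\rev_\alpha+12a\,w(M)+(T+3a)\,y(V).
\]
When we insert \eqref{eq:rev}, \eqref{eq:primal} and \eqref{eq:dual}, the terms $\Lambda$ and $\Sigma$ cancel.
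What remains is
\[
(T-28a)\,w(M)\le(T+3a)\bigl(y(V)+|z|\bigr)\le(T+3a)\Bigl(1+\frac1N\Bigr)\mu_w(H).
\]
Dividing by $T=aN$ yields $\mu_w(H)\ge(1-\frac{28}N)(1-\frac3N)(1-\frac1N)\,w(M)\ge(1-\frac{32}N)\,w(M)$.
\end{proof}

\subsection{Plain Rule}

Under the \emph{plain rule}, an account keeps a number $u$, initially $0$.
It adds every load to $u$, and it subtracts $\kappa$ from $u$ at the end of every matching step.
This subtraction is the release of capacity.
The account quotes
\[
q=\min\{1,\max\{0,u/a\}\}.
\]
This is a multiple of $1/N$, and (R) holds because the total amount released is $T$.

Call round $s$ \emph{bad} for an edge $e$ if $s<s_e$ and $\asur_s(e)>0$.

\begin{lemma}\label{lem:plain}
Under the plain rule, if every edge has at most $a^2$ bad rounds, then \textsc{Trade} returns a $(1-\eps)$-approximate maximum weight matching.
\end{lemma}

\begin{proof}
Let $P_\alpha$ be $\kappa$ times the sum of the quotes of $\alpha$ at all matching steps.
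We check the conditions of Proposition~\ref{prop:cert}.

Let $\phi(u)=\max_{y\in[0,1]}(uy-ay^2/2)$.
The quote is $\phi'(u)$, which is nondecreasing and $(1/a)$-Lipschitz in $u$.
As $\kappa/a=1/N$, the load of step $t$ raises $\phi(u)$ by at most $x_t(q_t+1/N)$.
Likewise, the release at a matching step $t$ lowers $\phi(u)$ by at least $\kappa(q_t-1/N)$.
There are $N^2$ matching steps, $\phi(0)=0$, and $u$ ends at $\ell_\alpha-T$.
So for every $y\in[0,1]$,
\[
y(\ell_\alpha-T)-a/2\le\phi(\ell_\alpha-T)\le\rev_\alpha-P_\alpha+a ,
\]
which implies \eqref{eq:A}.

By the definition of the surplus,
\[
\sum_{\alpha\in A(e)}\lambda_\alpha P_\alpha=(T-12a)w_e-\sum_{s=1}^T\asur_s(e).
\]
If $s<s_e$, then $e$ had nonpositive surplus when it was offered in the pass of round $s$.
During the rest of the round, each $u$ falls by at most $R\kappa=1$, so each quote falls by at most $1/a$.
Hence $\asur_s(e)\le4w_e/a$.
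Among the rounds $s<s_e$, only the bad ones have $\asur_s(e)>0$.
Therefore $\sum_{s<s_e}\asur_s(e)\le4aw_e$, and \eqref{eq:B} follows.
\end{proof}

For $a=N$, there are only $T=a^2$ rounds, so the hypothesis is automatic.
This already gives $N^2=O(1/\eps^2)$ passes for weighted general graphs.

\subsection{Sampling Missed Edges}\label{sec:sample}

We now use the sets $F_s$ to make bad rounds rare.

\begin{proof}[Proof of Theorem~\ref{thm:random}]
Let $a$ be the least power of two with $a^2\ge4p+1$.
If $a\ge N$, we reset $a=N$ and use Lemma~\ref{lem:plain} with no sampling, which takes $N^2=O(\sqrt p/\eps)$ passes.
So assume $a<N$, and set $K=\lceil n^{1/p}\rceil$ and $\nu=KBT$.

Say that round $s$ \emph{misses} $e$ if $\asur_s(e)>0$ and $e\notin H$ at the end of the round.
The \emph{importance} of an edge is $K^j$, where $j$ is the number of completed rounds that missed it.
We run \textsc{Trade} with the plain rule.
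During the pass of round $s$, we draw $\nu$ edges independently, with probabilities proportional to their importances, and we let $F_s$ be the set of edges drawn.

\begin{claim}\label{cl:sample}
Conditioned on the earlier rounds, the edges missed by round $s$ carry an expected fraction of at most $B/(\nu+1)$ of the total importance.
\end{claim}

\begin{proof}[Proof of Claim~\ref{cl:sample}]
The state at the end of the pass does not depend on the sample.
Let $e_1,\dots,e_{\nu+1}$ be independent draws.
The expected fraction equals the probability that $e_{\nu+1}$ is missed when $F_s=\{e_1,\dots,e_\nu\}$.
Suppose that this happens.

An edge that is in $F_s$ but stays outside $H$ is refused before every matching step.
Quotes do not fall between that offer and the matching step, so such an edge is not missed.
Hence $e_{\nu+1}\notin\{e_1,\dots,e_\nu\}$.

Now run the round with $F_s=\{e_1,\dots,e_{\nu+1}\}$ instead.
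A refused offer changes no state.
So if $e_{\nu+1}$ were never bought, the two runs would coincide, and by the previous paragraph $e_{\nu+1}$ would not be missed.
Thus $e_{\nu+1}$ occurs exactly once among the $\nu+1$ draws, and it is bought in the run that uses all of them.
By Lemma~\ref{lem:purchases}, at most $B$ indices have this property.
By symmetry, the index $\nu+1$ has it with probability at most $B/(\nu+1)$.
\end{proof}

By the claim, each round multiplies the expected total importance by at most $1+KB/\nu=1+1/T$.
The final expectation is therefore at most $3|E|\le n^3$.
With probability at least $1-1/n$, the final total is at most $n^4$, and then every edge is missed at most $4p$ times.
A bad round for $e$ either misses $e$ or inserts it into $H$.
So $e$ has at most $4p+1\le a^2$ bad rounds, and Lemma~\ref{lem:plain} applies.

The number of passes is $T=O(\sqrt p/\eps)$, plus one to find $W$.
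To evaluate importances, we store the average quote of every account over the matching steps of each round, and the round in which each edge of $H$ was inserted.
The draws are made by weighted reservoir sampling, whose running total takes $O(T)$ words.
The space is dominated by $\nu=O(n^{1+1/p}N^4\log2W)$.
\end{proof}

\subsection{Forecasting Rule}

We return to $F_s=\emptyset$ and remove the need for randomness.
Since the order of the stream is fixed, all rounds look alike to an account at a vertex $v$ of degree $d$: there are $d$ offer steps, and then $R$ matching steps.
The $j$-th offer step always belongs to the same edge.

\subparagraph*{Schedules.}
For $j\in[d]$, $s\in[T+1]$ and $r\in[R]$, the \emph{schedule} $\sigma(j,s,r)$ consists of the $j$-th offer step of each round before $s$, and the $r$-th matching step of each round from $s$ on.
So a schedule has exactly one step in each round.
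Let $\cS$ be the family of all schedules, counted with multiplicity, so that $|\cS|=d(T+1)R\le2dN^2$.

Ideally, $v$ would release its capacity at the steps where its edge in $M$ is priced.
It does not know this edge, so it hedges over all schedules.

\subparagraph*{The rule.}
Let $\eta=N\ln(1+a/N)$, and note that $a/2\le\eta\le a$.
At any moment, let $\ell$ be the total load of the account so far.
For $\sigma\in\cS$, let $c_\sigma$ be the number of completed steps of $\sigma$, and let $P_\sigma$ be the sum of the quotes at those steps.
For $y\in[0,1]$, let $\E_y$ denote expectation over $\sigma\in\cS$ with probabilities proportional to $e^{\eta(P_\sigma-c_\sigma y)}$.

At step $t$, let $c^+_\sigma=c_\sigma+1$ if $t\in\sigma$, and $c_\sigma^+=c_\sigma$ otherwise.
Define
\[
\psi(q)=aq+\E_q[c^+_\sigma]-\ell .
\]
The \emph{forecasting rule} quotes the largest $q\in\{0,1/N,\dots,1\}$ with $\psi(q)\le0$, and it quotes $0$ if there is none.
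Up to rounding, this is the plain rule with the forecast $\E_q[c_\sigma^+]$ in place of the amount released.
Property (R) holds because $c^+_\sigma\le T$.

\begin{lemma}\label{lem:forecast}
Suppose that $\ln|\cS|\le a^2$.
For every sequence of loads, every $\sigma\in\cS$, and every $y\in[0,1]$, the final values satisfy
\[
P_\sigma+y(\ell-T)\le\sum_tx_t\Bigl(q_t+\frac3N\Bigr)+3a .
\]
\end{lemma}

\begin{proof}
We track the minimum over $[0,1]$ of the potential
\[
f(y)=\frac a2y^2-\ell y-\frac1\eta\ln\sum_{\sigma\in\cS}e^{\eta(P_\sigma-c_\sigma y)} .
\]
Its derivatives are $f'(y)=ay-\ell+\E_y[c_\sigma]$ and $f''(y)=a-\eta\operatorname{Var}_y(c_\sigma)$.
During round $s$, all $c_\sigma$ and $c_\sigma^+$ lie in $\{s-1,s\}$, so their variances are at most $1/4$.
Consequently,
\begin{equation}\label{eq:curv}
f''\ge\frac{3a}4\qquad\text{and}\qquad \psi'(q)=a-\eta\operatorname{Cov}_q(c_\sigma^+,c_\sigma)\le\frac{5a}4 .
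\end{equation}

Consider a step with quote $q$ and load $x$.
Let $f_+$ be the potential after the step, and let $y^+$ be its minimizer over $[0,1]$.

\begin{claim}\label{cl:close}
We have $q\le y^+\le q+3/N$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{cl:close}]
The step does not change $P_\sigma-c_\sigma q$ for any $\sigma$.
So it does not change the distribution in $\E_q$, and $f_+'(q)=\psi(q)-x$.

If $q>0$, then $\psi(q)\le0$, so $f'_+(q)\le0$, and $y^+\ge q$ by strict convexity.
If $q<1$, then $\psi(q+1/N)>0$, so $\psi(q)\ge-5a/(4N)$ by \eqref{eq:curv}.
With $x\le a/N$, this gives $f_+'(q)\ge-9a/(4N)$.
Since $f_+''\ge3a/4$, we get $y^+\le q+3/N$.
The remaining cases are trivial.
\end{proof}

At $y=y^+$, the step changes each exponent $P_\sigma-c_\sigma y$ by $0$ or by $q-y^+\le0$.
Therefore
\[
\min f_+=f_+(y^+)\ge f(y^+)-xy^+\ge\min f-x\Bigl(q+\frac3N\Bigr).
\]
Initially, $\min f=-(\ln|\cS|)/\eta\ge-2a$.
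At the end, every $c_\sigma$ equals $T$, so $f(y)\le a/2-y(\ell-T)-P_\sigma$ for each $\sigma$ and $y$.
Summing the displayed inequality over all steps proves the lemma.
\end{proof}

\subsection{Whole Algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In a first pass, we compute $W$ and all degrees.
If $\Delta\le N^2$, we store the whole graph in a second pass and solve the problem exactly.
Otherwise, let $a_0$ be the least power of two with $a_0^2\ge\log_2(2\Delta^2)$.
We run \textsc{Trade} with $a=\min\{a_0,N\}$ and $F_s=\emptyset$.
We use the plain rule if $a=N$, and the forecasting rule if $a<N$.

\subparagraph*{Approximation.}
For $a=N$, Lemma~\ref{lem:plain} applies.
For $a<N$, every account has $|\cS|\le2\Delta N^2\le2\Delta^2$, so Lemma~\ref{lem:forecast} applies.
Let $e\in M$ and $\alpha=(v,i)\in A(e)$, and suppose that $e$ is the $j$-th edge of $v$ in the stream.
Define $P_\alpha$ as the average of $P_{\sigma(j,s_e,r)}$ over $r\in[R]$.
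For all other accounts, let $P_\alpha=0$.
Then \eqref{eq:A} follows from Lemma~\ref{lem:forecast}.

Now consider $\sum_{\alpha\in A(e)}\lambda_\alpha P_\alpha$.
A round $s<s_e$ contributes the price at which $e$ was refused, which is at least $(1-12/N)w_e$.
A round $s\ge s_e$ contributes exactly $(1-12/N)w_e-\asur_s(e)$.
As $T(1-12/N)=T-12a$, this gives \eqref{eq:B}.
Proposition~\ref{prop:cert} yields the approximation guarantee.

\subparagraph*{Passes.}
There are at most $1+aN=O(N\min\{N,\sqrt{\log2\Delta}\})$ passes.

\subparagraph*{Space and time.}
We keep a log of all purchases, recording the edge, the round, and the position of the step at each endpoint.
By Lemma~\ref{lem:purchases}, the log takes $O(n\eps^{-2}\log2W)$ words.
We also keep one position counter per vertex and one current quote per account.
The plain rule needs one more word per account, and the quotes of the forecasting rule are recomputed from the log by Lemma~\ref{lem:space} below.
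All surpluses are multiples of $1/N$ of size $O(W)$, so Edmonds' algorithm finds each required matching in polynomial time with $O(n+|H|)$ words.
\end{proof}

\subsection{Computing Quotes in Small Space}

The forecasting rule sums over too many schedules to store a weight for each.
We recompute what is needed instead.

\begin{lemma}\label{lem:space}
Let $N^2<\Delta$ and $a^2=O(\log n)$.
The next quote of an account can be computed exactly from the log, in polynomial time and with $O(nN^2)$ words of working space.
\end{lemma}

\begin{proof}
Let $\gamma=e^{\eta/N}=1+1/R$, and give each schedule the weight $\gamma^{NP_\sigma}$.
Just before step $t$ of round $s$, let $X$, $Y$ and $Y'$ be the total weights of the schedules whose step in round $s$ is before $t$, equal to $t$, and after $t$.
Then
\[
\E_q[c_\sigma^+]=s-1+\frac{X\gamma^{-Nq}+Y}{X\gamma^{-Nq}+Y+Y'} ,
\]
and $\ell$ can be read from the log.
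So these three numbers determine the quote.

In each round, $X$ starts at $0$ and grows by $Y\gamma^{Nq_t}$ at step $t$.
Let $\Omega_s$ be its value at the end of round $s$, and let $\Omega_0=|\cS|$.
In round $s$, the number $Y'$ is $\Omega_{s-1}$ minus the sum of the values of $Y$ so far in the round, including the current one.

It remains to find $Y$.
Write $q_{s,j}$ for the quote at the $j$-th offer step of round $s$, and put $U_{s,j}=\gamma^{N(q_{1,j}+\dots+q_{s-1,j})}$.
At that step, $Y=R(T+1-s)\,U_{s,j}$.
Write $\hat q_{s,r}$ and $Y_{s,r}$ for the quote and the value of $Y$ at the $r$-th matching step of round $s$.
Then $Y_{1,r}=d$, and
\[
Y_{s,r}=\gamma^{N\hat q_{s-1,r}}\,Y_{s-1,r}+\sum_{j\in[d]}U_{s,j}\qquad(s\ge2).
\]

Given $\Omega_0,\dots,\Omega_{s-1}$, we can therefore simulate rounds $1,\dots,s$ side by side.
We sweep through the $d+R$ positions, and at each position we treat the rounds in increasing order.
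For each round we keep only $X$, $Y'$, and the running sum of the $U_{s,j}$.
A full sweep produces $\Omega_s$.
So we make one full sweep for each completed round, and then one sweep up to the current step.

We hold $O(T)$ numbers at a time.
Each is a sum of at most $|\cS|$ powers $\gamma^k$ with integers $0\le k\le NT$.
After multiplication by $R^{NT}$, it is an integer of $O(NT)$ words.
The total is $O(NT^2)=O(a^2N^3)$ words, which is $O(nN^2)$ because $N<\sqrt n$.
\end{proof}

\section{Further Results}

Can a better pricing rule give $O(1/\eps)$ passes?
Consider one account with $T$ rounds of $d$ steps each and loads in $\{0,\kappa\}$, where $\kappa\le1$.
Say that a deterministic rule has \emph{markup} $\delta\ge0$ and \emph{regret} $\rho\ge0$ if
\begin{equation}\label{eq:regret}
\sum_{s=1}^Tq_{s,j}+y(\ell-T)\le\sum_tx_t(q_t+\delta)+\rho
\end{equation}
for all load sequences, all $j\in[d]$ and all $y\in[0,1]$.
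Lemma~\ref{lem:forecast} gives a guarantee of this form, and our analysis loses a relative error of order $(\rho+\delta T)/T$.
The next bound adapts Littlestone's binary search adversary~\cite{Lit}.

\begin{proposition}\label{prop:limit}
Let $D\in[T]$ and $d\ge2^D(8T/\kappa+1)$. Every rule satisfies $\rho+\delta T\ge\sqrt D/36$.
\end{proposition}

\begin{proof}
We may assume $\rho\le T$.
Define a random walk with $y_0=1/2$ as follows.
If $s\le D$ and $|y_{s-1}-1/2|<3/16$, let $y_s=y_{s-1}\pm1/(16\sqrt D)$ with a fair sign.
Otherwise let $y_s=y_{s-1}$.
The walk stays in $[1/4,3/4]$.
The variance of $y_D$ is at most $1/256$, so by Chebyshev's inequality the walk makes all $D$ moves with probability at least $8/9$.

Let $J_0$ be an interval of $2^D(\lfloor8T/\kappa\rfloor+1)$ positions.
Each step $t$ gets a target $\theta_t$.
In a round $s\le D$, the target is $y_{s-1}$ up to the end of the first half of $J_{s-1}$, and $y_s$ afterwards.
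Let $J_s$ be the second half of $J_{s-1}$ if $y_s>y_{s-1}$, and the first half otherwise.
In later rounds, the target is $y_D$.
Thus, in every round $s$, the target on $J_D$ is $\max\{y_{s-1},y_s\}$.
We give step $t$ the load $\kappa$ exactly when $q_t+\delta\le\theta_t$.

Taking $y=1$ in \eqref{eq:regret} gives $\ell-T\le3\ell/4+T$, so at most $8T/\kappa$ steps are loaded.
Hence some position $j\in J_D$ is never loaded.
For this $j$ and $y=y_T$, inequality \eqref{eq:regret} gives
\[
\sum_{s=1}^T\max\{y_{s-1},y_s\}-\delta T+y_T(\ell-T)\le\sum_tx_t\theta_t+\rho .
\]
The targets form a martingale that ends at $y_T$, and $x_t$ is determined by the targets up to step $t$.
So $\E[y_T\ell]=\E\sum_tx_t\theta_t$.
Taking expectations and using $\E y_s=1/2$, we obtain
\[
\rho+\delta T\ge\frac12\sum_{s=1}^T\E|y_s-y_{s-1}|\ge\frac12\cdot\frac89\cdot\frac{D}{16\sqrt D}=\frac{\sqrt D}{36}. \qedhere
\]
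\end{proof}

For $d\ge(9T/\kappa)^2$, we may take $D=\min\{T,\lfloor\frac12\log_2d\rfloor\}$.
A relative error of $O(\eps)$ then forces $T=\Omega(\min\{1/\eps^2,\sqrt{\log d}/\eps\})$, which matches Theorem~\ref{thm:main}.
This limits only rules of the form \eqref{eq:regret}, in which each vertex sets its price from its own loads.
It is not a lower bound for streaming algorithms, and Open Question~1 of~\cite{Ass} remains open.

\end{document}
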